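# There are only finitely many universal optima in each dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cohn and Kumar conjectured in 2007 that for each $n\ge3$ only finitely many configurations on $S^{n-1}$ minimize energy for every completely monotonic potential. This was known only for $n=3$. We prove the conjecture for all $n\ge 3$. More generally, universal optima have bounded size on every compact manifold that is not flat. The obstruction is local: near a point of nonzero curvature, no sufficiently fine and evenly spaced configuration is in equilibrium under all force laws.

## 1. Introduction

A finite set $X\subset S^{n-1}$ is *universally optimal* if, among sets of its size, it minimizes
$$\sum_{x\ne y\in X} f(|x-y|^2)$$
for every completely monotonic $f$. Equivalently, it minimizes $\sum_{x\neq y} h(\langle x,y\rangle)$ for every absolutely monotone $h$.

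Cohn and Kumar [CK] proved that simplices, cross polytopes, the icosahedron, the 600-cell, the minimal vectors of the $E_8$ and Leech lattices, and several other configurations are universally optimal. Universal optima are the central equality cases of linear programming bounds for energy. For example, the upper and lower bounds of Boyvalenkov, Dragnev, Hardin, Saff and Stoyanova [BDHSS] coincide for codes attaining the Levenshtein bound, and those codes are universally optimal.

A basic question is how many universal optima there are. On the circle, every regular polygon is one. Cohn and Kumar wrote [CK, §1]:

> We conjecture that for each $n\ge3$ there are only finitely many universal optima in $\mathbb R^n$, but we cannot prove it even for $n=4$.

### Previous results

Leech [L] classified the *balanced* subsets of $S^2$, meaning those in equilibrium under every force law. His classification yields the complete lists of universal optima in $S^2$ [CK] and in $\mathbb{RP}^2$ [CW]. No such classification is known in higher dimensions, where balanced sets can have trivial symmetry group [CEKS].

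For $n\ge4$, the sizes $n+1<N<2n$ are excluded in [CK]. The 24-cell is not universally optimal [CCEK], and a recent preprint [P] excludes $N=24$ for $n=4$. Finiteness is known for $Q$-polynomial association schemes of a given first multiplicity at least three [MW], but universal optima are not known to have such structure. After extensive computer searches, Ballinger et al. [BBCGKS] wrote that they saw "no convincing arguments for why huge universal optima should not exist". To my knowledge, no bound on the size of a universal optimum was known for any $n\ge4$.

### New results

**Theorem 1.** *For every $n\ge3$ there are only finitely many universally optimal subsets of $S^{n-1}$, up to isometry. An upper bound for their size is computable from $n$.*

The size bound does not depend on the symmetry of the sphere. Let $M$ be a smooth $d$-manifold without boundary. Call a metric $\rho$ inducing its topology *smooth* if $c=\rho^2$ is smooth near the diagonal of $M\times M$ and
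$$g_x=\tfrac12\operatorname{Hess}_y c(x,y)\big|_{y=x}$$
is positive definite for every $x$. Then $g$ is a Riemannian metric.

The geodesic distance of a Riemannian manifold is smooth in this sense. So is the Euclidean distance on a submanifold of $\mathbb R^n$. The latter includes the chordal distances on spheres, projective spaces and Grassmannians.

For $s>0$, let $E_s(X)=\sum_{x\ne y\in X}\rho(x,y)^{-s}$ be the Riesz energy. A universal optimum, defined with $f(\rho^2)$, minimizes every $E_s$.

**Theorem 2.** *Let $M$ be compact, with a smooth metric $\rho$ for which $g$ is not flat. There is $N_0$ with the following property. If a finite set $X\subset M$ minimizes $E_s$ among sets of its size for arbitrarily large values of $s$, then $|X|\le N_0$. In particular, universal optima in $M$ have bounded size.*

This covers all real, complex, quaternionic and octonionic projective spaces other than the circle $\mathbb{RP}^1$. In this generality only the size can be bounded, because universal optima can occur in continuous families [CKM].

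Both theorems follow from a local statement. Write $\nabla_1$ for the differential in the first variable. A finite set $X\subset M$ is *balanced at $x\in X$ for the radius $r$* if $c$ is smooth near the pairs involved and
$$\sum_{y\in X,\ \rho(x,y)=r}\nabla_1c(x,y)=0. \tag{1}$$
On the sphere, (1) says that the sum of the points at distance $r$ from $x$ is a multiple of $x$. Leech's balanced sets are those satisfying this for all $x$ and $r$.

Call $X$ a *balanced $(K,R,\delta)$-net at $p\in M$* if:

* **(N1)** distinct points of $X$ are at distance at least $\delta$;
* **(N2)** every point of $M$ within $R\delta$ of $p$ is within $K\delta$ of $X$;
* **(N3)** $X$ is balanced at every $x\in X$ within $R\delta$ of $p$, for every radius $r\le R\delta$.

**Theorem 3.** *Let $\rho$ be a smooth metric on $M$, and suppose that the curvature tensor of $g$ is nonzero at $p$. For every $K\ge1$ there is $R\geq 1$ such that no balanced $(K,R,\delta)$-net at $p$ exists with $0<\delta\le1/R$.*

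Theorem 3 also gives information about minimizers of a single energy.

**Theorem 4.** *Let $d\ge2$.*

*(a) Balanced $N$-point subsets of $S^d$ have minimal distance $o(N^{-1/d})$ as $N\to\infty$. In particular, no sufficiently large optimal spherical code is balanced.*

*(b) Fix $s>d-2$ with $s\ne d$. For all sufficiently large $N$, every $N$-point minimizer of $E_s$ on $S^d$ is unbalanced, and it is a critical point of $E_{s'}$ for at most $N-2$ exponents $s'>0$.*

### Outline of the proof

Rescaling finer and finer balanced nets produces a balanced set in $\mathbb R^d$. This is not yet a contradiction: every lattice is balanced, and $E_8$ and the Leech lattice are even universally optimal [CKMRV]. We therefore study the first-order difference between the nets and their flat limit. There are three steps.

1. Balance allows each point to be located by trilateration from points closer to the origin by a fixed factor. This forces the first-order difference to grow at most polynomially.
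2. Balance makes summation over the limit set an exact quadrature rule for band-limited functions.
3. The quadrature rule shows that the first-order change in distances is translation invariant. This is incompatible with curvature.

Linearizing about the nearest member of a family of exact solutions is a familiar device in geometric analysis; see for example [AA]. The proofs of Theorems 1–3 use only textbook facts.

## 2. Balanced patterns in Euclidean space

Let $B_r$ be the closed ball of radius $r$ about $0\in\mathbb R^d$. Throughout this section, $Y\subset\mathbb R^d$ is a set whose distinct points are at distance at least $1$ and which meets every closed ball of radius $K$.

A *balanced pattern* on $Y$ assigns to each $x\in Y$ a partition of $Y$ into sets, called the *cells at $x$*, such that each cell $S$ at $x$ satisfies
$$|y-x|\text{ is constant for }y\in S,\qquad \sum_{y\in S}(y-x)=0. \tag{2}$$
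Cells are finite. A sphere about $x$ may contain several cells. Fix a balanced pattern on $Y$.

### 2.1 Trilateration from the inside

**Lemma 5.** *There are $R_0\ge12K$ and $C_0$, depending only on $d$ and $K$, with the following property. For every $y\in Y$ with $r=|y|>R_0$, there are points $x_1,\dots,x_d,z_1,\dots,z_d\in Y\cap B_{0.9r}$ such that $y$ and $z_i$ lie in the same cell at $x_i$, and*
$$|w|\le \frac{C_0}{r}\max_i|\langle y-x_i,w\rangle|\qquad\text{for all }w\in\mathbb R^d. \tag{3}$$

*Proof.* Take an orthonormal basis $\theta_1,\dots,\theta_d$ with $\theta_1=y/r$. Choose $x_i\in Y$ within $K$ of $y/2-r\theta_i/4$. Then $(y-x_i)/r$ is within $K/r$ of $\theta_1/2+\theta_i/4$. In the chosen basis, these last vectors form a fixed triangular matrix with nonzero diagonal. This gives (3) when $R_0$ is large enough. Also $|x_i-y/2|\le r/4+K\le r/3$.

By (2), the cell at $x_i$ containing $y$ contains a point $z_i$ with $\langle z_i-x_i,x_i\rangle\le0$. Since $|z_i-x_i|=|y-x_i|$, both $|z_i|^2$ and $|x_i|^2$ are at most
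$$|x_i|^2+|y-x_i|^2=\frac{r^2}2+2\left|x_i-\frac y2\right|^2\le\frac{13}{18}r^2<(0.9r)^2.\qquad\square$$

### 2.2 Exact quadrature

The *spectrum* of a continuous function of polynomial growth is the support of its distributional Fourier transform. Translation, differentiation and multiplication by polynomials do not enlarge the spectrum. The functions with spectrum contained in $\{0\}$ are the polynomials.

Each series over $Y$ below has as its summand a Schwartz function times a function of polynomial growth. Since $Y$ is separated, these series may be rearranged and differentiated termwise.

The next lemma is a weak form of Beurling's sampling theorem, proved by the standard argument with Bernstein's inequality.

**Lemma 6.** *There is $\beta>0$ such that every continuous function of polynomial growth that has spectrum in $B_{2\beta}$ and vanishes on $Y$ is identically zero.*

*Proof.* Fix a real Schwartz function $\psi$ with $\widehat\psi=1$ near $B_2$. Put
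$$\beta=(2K\|\nabla\psi\|_1)^{-1},\qquad \psi_\beta(x)=\beta^d\psi(\beta x).$$
If $f$ is as in the statement, then $f=f*\psi_\beta$.

Choose $k\ge 0$ with $f(x)=O((1+|x|)^k)$. For $L\ge1$, let $\omega(x)=(1+|x|/L)^k$ and $m=\sup|f|/\omega<\infty$. Since $\omega(x+h)\le\omega(x)\omega(h)$, we have
$$|\nabla f(x)|\le m\,\omega(x)\int\omega\,|\nabla\psi_\beta|.$$
Every point is within $K$ of a zero of $f$. Hence
$$m\le m\cdot K(1+K/L)^k\int\omega\,|\nabla\psi_\beta|.$$
As $L\to\infty$, the factor multiplying $m$ on the right tends to $K\beta\|\nabla\psi\|_1=1/2$. So $m=0$ for large $L$. $\square$

Fix a real radial Schwartz function $\Phi$ such that $\widehat\Phi$ is nonnegative, is supported in $B_{2\beta}$, and equals $1$ on $B_\beta$. Note that $\Phi(0)>0$. For $0<\varepsilon\le1/4$, let $F_\varepsilon(x)$ be the multiple of $\Phi(\varepsilon x)^2$ with integral $1$. It is a nonnegative radial Schwartz function with spectrum in $B_{4\varepsilon\beta}\subset B_\beta$.

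For every smooth radial function $F$ and every cell $S$ at $x$, (2) gives
$$\sum_{y\in S}\nabla F(x-y)=0. \tag{4}$$

**Lemma 7.** *There is $\alpha>0$ such that every Schwartz function $H$ with spectrum in $B_\beta$ satisfies*
$$\sum_{y\in Y}H(y)=\alpha\int_{\mathbb R^d}H.$$

*Proof.* Let $U(z)=\sum_{y\in Y}\Phi(z-y)$. Its partial derivatives are bounded, have spectrum in $B_{2\beta}$, and vanish on $Y$ by (4). By Lemma 6, $U$ is a constant $\alpha$. Since $H=H*\Phi$,
$$\sum_{y\in Y}H(y)=\int H(z)U(z)\,dz=\alpha\int H.$$
For small $\varepsilon$, the function $F_\varepsilon$ is positive on $B_K$, which meets $Y$. Taking $H=F_\varepsilon$ shows that $\alpha>0$. $\square$

### 2.3 A Liouville theorem

In the next proposition, $u$ represents an infinitesimal displacement of the points, and $P$ an infinitesimal change in the squared distance function.

**Proposition 8.** *Let $P$ be a real polynomial on $\mathbb R^d\times\mathbb R^d$, and let $u:Y\to\mathbb R^d$ have polynomial growth. Put*
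$$e(x,y)=2\langle y-x,\,u(y)-u(x)\rangle+P(x,y).$$
*Suppose that for every $x\in Y$ and every cell $S$ at $x$,*
$$e(x,y)\text{ is constant for }y\in S, \tag{5}$$
$$\sum_{y\in S}\big[2(u(x)-u(y))+\nabla_1P(x,y)\big]=0. \tag{6}$$
*Then $u$ extends to a polynomial map $\mathbb R^d\to\mathbb R^d$. For this extension, the polynomial $e(x,x+v)$ does not depend on $x$.*

*Proof.* Multiply (6) by the common value of $F_\varepsilon(x-y)$ on $S$, and sum over the cells at $x$. By Lemma 7, for $x\in Y$,
$$u(x)=\frac1\alpha\sum_{y\in Y}F_\varepsilon(x-y)u(y)-\frac12\int F_\varepsilon(v)\,(\nabla_1P)(x,x+v)\,dv.$$
The right side is defined for all $x\in\mathbb R^d$ and has polynomial growth. Its second term is a polynomial, so its spectrum lies in $B_{4\varepsilon\beta}$. It agrees with $u$ on $Y$ for every $\varepsilon$, so by Lemma 6 it does not depend on $\varepsilon$. Its spectrum is therefore contained in $\{0\}$, and it is the required polynomial extension.

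Now $e$ is a polynomial on $\mathbb R^d\times\mathbb R^d$, and
$$\nabla_1e(x,y)=2(u(x)-u(y))+\nabla_1P(x,y)-2Du(x)^{T}(y-x).$$
By (6) and (2), every cell $S$ at $x\in Y$ satisfies
$$\sum_{y\in S}\nabla_1e(x,y)=0. \tag{7}$$

Let $F=F_{1/4}$. For $z\in\mathbb R^d$, define
$$W(z)=\sum_{y\in Y}F(z-y)\,e(z,y)^2=\alpha\int F(v)\,e(z,z+v)^2\,dv.$$
The second equality is Lemma 7, and it shows that $W$ is a polynomial.

Differentiate the series at a point $x\in Y$ and group its terms by cells at $x$. Let $F_S$ and $e_S$ be the constant values of $F(x-y)$ and $e(x,y)$ on $S$. By (4) and (7),
$$\nabla W(x)=\sum_S\Big[e_S^2\sum_{y\in S}\nabla F(x-y)+2F_S\,e_S\sum_{y\in S}\nabla_1e(x,y)\Big]=0.$$
By Lemma 6, $W$ is constant.

The map $z\mapsto e(z,z+\cdot)$ is a polynomial map into a finite-dimensional space of polynomials in $v$. On that space, $\phi\mapsto(\int F\phi^2)^{1/2}$ is a norm. Since $W$ is constant, the map is bounded. A bounded polynomial map is constant. $\square$

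## 3. Proof of Theorem 3

Suppose that the theorem fails for some $K$. Then for every integer $j\ge1$ there is a balanced $(K,j,\delta_j)$-net $X_j$ at $p$ with $0<\delta_j\le1/j$.

### Step 1. Expansion of the distance

Use normal coordinates for $g$ centred at $p$. Choose the chart small enough that $\rho$ is comparable to the coordinate distance on it. The chart contains a $\rho$-ball about $p$.

Let $\kappa(x,v)$ be $|x\wedge v|^2$ times the sectional curvature at $p$ of the plane spanned by $x$ and $v$, with $\kappa(x,v)=0$ when $x,v$ are dependent. This is a polynomial, quadratic in each of $x$ and $v$. The standard expansion of the metric is
$$g_x(v,v)=|v|^2-\tfrac13\kappa(x,v)+O(|x|^3|v|^2).$$

The function $c(m-v/2,m+v/2)$ is even in $v$ and vanishes at $v=0$. Its quadratic part in $v$ is $g_m(v,v)$. Its Taylor polynomial of degree four at $(m,v)=(0,0)$ is therefore
$$|v|^2-\tfrac13\kappa(m,v)+q(v)$$
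for some quartic form $q$. Note that $\kappa(x+v/2,v)=\kappa(x,v)$. Define a polynomial $Q$ by
$$Q(x,x+v)=-\tfrac13\kappa(x,v)+q(v). \tag{8}$$
Taylor's theorem gives
$$c_j(x,y):=\delta_j^{-2}c(\delta_jx,\delta_jy)=|x-y|^2+\delta_j^2\,Q_j(x,y), \tag{9}$$
where $Q_j\to Q$ locally uniformly, together with first derivatives.

### Step 2. The limiting pattern

Let $Y_j\subset\mathbb R^d$ be the part of $X_j$ in the chart, dilated by $1/\delta_j$. On every bounded region, $Y_j$ is $(1-o(1))$-separated and $(K+o(1))$-dense. After passing to a subsequence, $Y_j$ converges locally to a set $Y$ that is $1$-separated and meets every closed ball of radius $K$.

For each $y\in Y$ and all large $j$, there is a unique $y^j\in Y_j$ with $|y^j-y|<1/4$, and $y^j\to y$. For each $r$ and all large $j$, every point of $Y_j\cap B_r$ equals $y^j$ for some $y\in Y\cap B_{r+1}$.

The set $Y^3$ is countable. By a diagonal argument, we may assume that for each triple $x,y,z\in Y$ the equality
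$$c_j(x^j,y^j)=c_j(x^j,z^j)$$
either holds for all large $j$ or fails for all large $j$. Put $y$ and $z$ in the same cell at $x$ when it holds for all large $j$. For each $x$ this defines a partition of $Y$.

Let $S$ be a cell at $x$. By (9), $|y-x|$ is constant on $S$, so $S$ is finite. For large $j$, the set $\{y^j:y\in S\}$ corresponds to *all* the points of $X_j$ at one particular distance from $\delta_jx^j$. Indeed, any point at that distance is within $O(\delta_j)$ of $p$. After rescaling it equals $z^j$ for some $z$ in a fixed finite subset of $Y$, and for large $j$ this forces $z\in S$.

Hence (N3) gives, for all large $j$,
$$\sum_{y\in S}\nabla_1c_j(x^j,y^j)=0. \tag{10}$$
This includes the cell $\{x\}$, since $\nabla_1c$ vanishes on the diagonal. Letting $j\to\infty$ gives $\sum_{y\in S}(y-x)=0$. Thus the cells form a balanced pattern on $Y$.

### Step 3. Subtracting the nearest flat realization

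Let $V$ be the linear space of symmetric matrices $G$ such that $\langle y-x,G(y-x)\rangle$ is constant on every cell at every $x\in Y$. It contains the identity matrix. Let
$$\mathcal A=\{x\mapsto Ax+b:\ A\in GL_d(\mathbb R),\ A^TA\in V,\ b\in\mathbb R^d\}.$$
The map $A\mapsto A^TA$ is a submersion from $GL_d(\mathbb R)$ to the symmetric matrices. So $\mathcal A$ is a smooth submanifold of the space of affine maps, with
$$T_{\mathrm{id}}\mathcal A=\{x\mapsto Bx+b:\ B+B^T\in V,\ b\in\mathbb R^d\}. \tag{11}$$

Let $Y^\circ=Y\cap B_{R_0}$, with $R_0$ as in Lemma 5. For maps $f:Y^\circ\to\mathbb R^d$, use the Euclidean norm
$$\|f\|^2=\sum_{y\in Y^\circ}|f(y)|^2$$
and its inner product. Since $R_0>2K$, the set $Y^\circ$ lies in no hyperplane. So this is also a norm on affine maps.

Fix a compact neighbourhood of the identity in $\mathcal A$. For large $j$, choose $a_j(x)=A_jx+b_j$ in it to minimize $\sum_{y\in Y^\circ}|y^j-a_j(y)|^2$. Comparison with the identity shows that $a_j\to\mathrm{id}$. Put
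$$w_j(y)=y^j-a_j(y).$$
For large $j$ the minimum is interior, so $w_j$ is orthogonal on $Y^\circ$ to $T_{a_j}\mathcal A$. Normalize by setting
$$\eta_j=\delta_j^2+\|w_j\|,\qquad \lambda_j=\delta_j^2/\eta_j,\qquad u_j=w_j/\eta_j.$$
After passing to a subsequence, $\lambda_j\to\lambda\in[0,1]$ and $u_j\to u$ on $Y^\circ$. The tangent spaces of $\mathcal A$ vary continuously, so
$$\lambda+\|u\|=1,\qquad u\perp T_{\mathrm{id}}\mathcal A\ \text{ on }Y^\circ. \tag{12}$$

### Step 4. Convergence and polynomial growth

For $x,y\in Y$ and large $j$, define
$$e_j(x,y)=\eta_j^{-1}\big(c_j(x^j,y^j)-|A_j(y-x)|^2\big).$$
Since $A_j^TA_j\in V$, the function $e_j(x,\cdot)$ is constant on any given cell at $x$ for all large $j$. We have
$$y^j-x^j=A_j(y-x)+\eta_j\big(u_j(y)-u_j(x)\big). \tag{13}$$
Together with (9), this gives the exact identity
$$e_j(x,y)=\big\langle y^j-x^j+A_j(y-x),\ u_j(y)-u_j(x)\big\rangle+\lambda_jQ_j(x^j,y^j). \tag{14}$$

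We claim that $u_j(y)$ converges for every $y\in Y$. Every ball contains finitely many points of $Y$, so we may use induction on $|y|$. The claim holds on $Y^\circ$.

For $|y|>R_0$, take $x_i,z_i$ from Lemma 5. For large $j$,
$$e_j(x_i,y)=e_j(x_i,z_i)\qquad(i=1,\dots,d). \tag{15}$$
By (14), this is a system of $d$ linear equations for $u_j(y)$. Its coefficient vectors tend to $2(y-x_i)$, which form a basis by (3). All its other terms converge, by the induction hypothesis. Hence $u_j(y)$ converges. Call the limit $u(y)$.

Consequently $e_j(x,y)$ converges to
$$e(x,y)=2\langle y-x,u(y)-u(x)\rangle+\lambda Q(x,y),$$
and $e$ satisfies (5).

Next insert (9) and (13) into (10). The term $A_j\sum_{y\in S}(y-x)$ is exactly zero. Dividing by $\eta_j$ and letting $j\to\infty$ gives
$$\sum_{y\in S}\big[2(u(x)-u(y))+\lambda\nabla_1Q(x,y)\big]=0.$$
This is (6) with $P=\lambda Q$.

It remains to bound the growth of $u$. The limit of (15) is
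$$2\langle y-x_i,u(y)-u(x_i)\rangle=2\langle z_i-x_i,u(z_i)-u(x_i)\rangle+\lambda\big(Q(x_i,z_i)-Q(x_i,y)\big).$$
Let $\mu(r)=\max_{Y\cap B_r}|u|$. Since $Q$ has degree at most four, inequality (3) gives
$$\mu(r)\le C\big(\mu(0.9r)+r^3\big)\qquad(r>R_0),$$
with $C$ independent of $r$. Iterating this $O(\log r)$ times shows that $u$ has polynomial growth.

### Step 5. The contradiction

By Proposition 8, $u$ is a polynomial map and $e(x,x+v)$ does not depend on $x$. Put
$$G_{ik}=\partial_iu_k+\partial_ku_i,$$
where subscripts on $u$ now denote components. By (8), the part of $e(x,x+v)$ that is quadratic in $v$ is $\langle v,G(x)v\rangle-\frac\lambda3\kappa(x,v)$. Therefore
$$\langle v,G(x)v\rangle=\langle v,G(0)v\rangle+\tfrac\lambda3\kappa(x,v). \tag{16}$$

Some plane has sectional curvature $\sigma\ne0$ at $p$. Take orthonormal coordinates in which it is the $(x_1,x_2)$-plane. For $x$ and $v$ in this plane, $\kappa(x,v)=\sigma(x_1v_2-x_2v_1)^2$. So on this plane, up to additive constants,
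$$G_{11}=\tfrac{\lambda\sigma}3x_2^2,\qquad G_{22}=\tfrac{\lambda\sigma}3x_1^2,\qquad G_{12}=-\tfrac{\lambda\sigma}3x_1x_2.$$
The definition of $G$ implies Saint-Venant's identity
$$\partial_2^2G_{11}+\partial_1^2G_{22}-2\,\partial_1\partial_2G_{12}=0.$$
The left side equals $2\lambda\sigma$. Hence $\lambda=0$.

By (16), $G$ is now constant. Since
$$2\,\partial_i\partial_ku_l=\partial_iG_{kl}+\partial_kG_{il}-\partial_lG_{ik},$$
the map $u$ is affine: $u(x)=Bx+b$ with $B+B^T=G$. Then $e(x,y)=\langle y-x,G(y-x)\rangle$, and (5) says that $G\in V$.

By (11), $u\in T_{\mathrm{id}}\mathcal A$. The orthogonality in (12) forces $\|u\|=0$. Thus $\lambda+\|u\|=0$, contradicting (12). This proves Theorem 3. $\blacksquare$

## 4. Universal optima

Let $M$ be compact. Choose $r_0>0$ such that $c$ is smooth on $\{\rho<r_0\}$. The argument for part (b) of the next lemma is standard; compare [CEKS, §1].

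**Lemma 9.** *Let $X\subset M$ have $N\ge2$ points and minimal distance $\delta$. Suppose that $X$ minimizes $E_s$ for all $s$ in an unbounded set $\Sigma\subset(0,\infty)$. Then:*

*(a) every point of $M$ is within $\delta$ of $X$;*

*(b) $X$ is balanced at each of its points for every radius $r<r_0$.*

*Proof.* (a) Suppose that $z$ is at distance $\delta'>\delta$ from $X$. Replace one point of a closest pair by $z$. The change in $E_s$ is at most
$$2\big((N-1)(\delta')^{-s}-\delta^{-s}\big).$$
This is negative for large $s$, a contradiction.

(b) Fix $x\in X$, and let $\Gamma_r$ denote the left side of (1). For $s\in\Sigma$, the point $x$ is a local minimum of
$$z\mapsto\sum_{y\in X\setminus\{x\}}\rho(z,y)^{-s}.$$
The terms with $\rho(x,y)<r_0$ are smooth near $x$. Their total differential at $x$ is $-\frac s2\sum_{0<r<r_0}r^{-s-2}\Gamma_r$. By the triangle inequality, each other term changes by at most $(s\,r_0^{-s-1}+o(1))\rho(z,x)$ as $z\to x$. Minimality therefore gives
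$$\Big|\sum_{0<r<r_0}r^{-s-2}\,\Gamma_r\Big|_g\le2N\,r_0^{-s-1}\qquad(s\in\Sigma).$$
Suppose that some $\Gamma_r$ with $r<r_0$ is nonzero, and take the smallest such $r$. Multiplying by $r^{s+2}$ and letting $s\to\infty$ in $\Sigma$ gives $\Gamma_r=0$, a contradiction. $\square$

**Proof of Theorem 2.** Choose a point $p$ of nonzero curvature, and take $R$ from Theorem 3 with $K=1$. Let $X$ be as in Lemma 9. If $\delta<\min(1,r_0)/R$, then $X$ is a balanced $(1,R,\delta)$-net at $p$ with $\delta\le 1/R$, which is impossible. So $\delta\ge\min(1,r_0)/R$, and compactness of $M$ bounds $|X|$. $\blacksquare$

**Proof of Theorem 1.** For $n\ge3$ the sphere $S^{n-1}$ is not flat. By Theorem 2, a universal optimum $X$ has at most $N_0$ points.

*Finiteness up to isometry.* Here $c$ is smooth everywhere, so Lemma 9(b) applies to all radii. Let $t$ be an inner product between distinct points of $X$. Join two points when their inner product is $t$, and discard the isolated vertices. For each vertex $x$ of the resulting graph, balance gives
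$$\frac1{\deg x}\sum_{y\sim x}y=t\,x.$$
Thus, for any vertex $x_0$, the nonzero function $\langle\cdot,x_0\rangle$ is an eigenvector of the graph's random walk matrix, with eigenvalue $t$.

There are finitely many graphs on at most $N_0$ vertices. So there are finitely many possible inner products, and hence finitely many possible Gram matrices. The Gram matrix determines $X$ up to isometry.

*Computability.* Fix $p\in S^{n-1}$. For an integer $m\ge1$, consider the statement that a balanced $(1,m,\delta)$-net at $p$ exists for some $0<\delta\le1/m$.

Points farther than $2m\delta$ from $p$ can be deleted from such a net. By comparing volumes in $\mathbb R^n$, at most $(4m+1)^n$ points remain. The statement is therefore a first-order sentence about the real field, and it is decidable by Tarski's theorem.

By Theorem 3 it is false for some $m$, which can be found by testing $m=1,2,\dots$ in turn. By Lemma 9, every universal optimum with at least two points then has minimal distance greater than $1/m$. Hence it has at most $(2m+1)^n$ points. $\blacksquare$

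## 5. Proof of Theorem 4

We use three published results. The constants $C$ depend only on $d$.

* **Wongkew [W].** Let $Z$ be the zero set of a nonzero polynomial of degree at most $\ell$ on $\mathbb R^{d+1}$. The $\delta$-neighbourhood of $Z\cap B_1$ has volume at most $C\sum_{k=1}^{d+1}(\ell\delta)^k$.
* **Fazekas–Levenshtein [FL].** Every point of $S^d$ is within $C/t$ of any given spherical $t$-design, for $t\ge1$.
* **Kuijlaars–Saff [KS] for $s>d$, and Dragnev–Saff [DS] for $d-2<s<d$.** The $N$-point minimizers of $E_s$ on $S^d$ have minimal distance at least $c_{d,s}N^{-1/d}$, where $c_{d,s}>0$.

**(a)** Fix $a>0$. Let $X\subset S^d$ be balanced, with $N$ points and minimal distance $\delta$, and suppose that $N\delta^d\ge a$. We must bound $N$ in terms of $a$ and $d$.

Let $P_\ell$ be the Gegenbauer polynomial of degree $\ell\ge1$ for $S^d$, and put
$$\varphi_\ell(z)=\sum_{y\in X}P_\ell(\langle z,y\rangle).$$
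This is a spherical harmonic of degree $\ell$. Since $X$ is balanced, its tangential gradient vanishes on $X$.

Suppose that $\varphi_\ell\ne0$, and extend it to a homogeneous polynomial of degree $\ell$. It is not constant on the sphere. So some polynomial $(z_i\partial_k-z_k\partial_i)\varphi_\ell$ is nonzero. This polynomial is homogeneous of degree $\ell$ and vanishes on $X$, so its zero set $Z$ contains the rays through $X$.

The $N$ sets
$$\{\tau z:\ \tfrac12\le\tau\le1,\ z\in S^d,\ |z-x|<\delta/2\},\qquad x\in X,$$
are disjoint and lie within $\delta$ of $Z\cap B_1$. Each has volume at least $c_d\delta^d$ with $c_d>0$. Wongkew's bound gives
$$c_d\,a\le C\sum_{k=1}^{d+1}(\ell\delta)^k.$$
Hence $\ell\delta\ge\varepsilon$ for some $\varepsilon=\varepsilon(a,d)>0$.

Thus $\varphi_\ell=0$ for $1\le\ell<\varepsilon/\delta$. For small $\delta$, this says that $X$ is a $t$-design with $t\ge\varepsilon/(2\delta)$. By [FL], every point of $S^d$ is within $K\delta$ of $X$, where $K=K(a,d)$. Theorem 3 now bounds $\delta$ from below, and so bounds $N$ from above.

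Optimal codes have minimal distance at least a constant times $N^{-1/d}$, by the greedy construction. So large optimal codes are not balanced.

**(b)** By the separation estimate and part (a), a minimizer $X$ is unbalanced once $N$ is large. Choose $x\in X$ and a tangent vector $\xi$ at $x$ such that the numbers $\Gamma_r(\xi)$ are not all zero. If $X$ is critical for $E_{s'}$, then
$$\sum_{r>0}\Gamma_r(\xi)\,r^{-s'-2}=0.$$
The left side is a nonzero exponential sum in $s'$ with at most $N-1$ terms. By Rolle's theorem it has at most $N-2$ real zeros. $\blacksquare$

## 6. Remarks

**Curvature is necessary.** Regular polygons are universally optimal on the circle. Every flat torus $\mathbb R^d/\Lambda$ carries the arbitrarily fine nets $k^{-1}\Lambda/\Lambda$, which are balanced for all radii below the injectivity radius.

**Even spacing is necessary in Theorem 3.** Consider the Heisenberg group, with product
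$$(x,y,z)(x',y',z')=\big(x+x',\ y+y',\ z+z'+\tfrac12(xy'-yx')\big).$$
Give it the left-invariant Riemannian metric that is standard at the origin. This metric is not flat.

The subgroup $\varepsilon\mathbb Z\times\varepsilon\mathbb Z\times\frac{\varepsilon^2}2\mathbb Z$ is $O(\varepsilon)$-dense. It is preserved by the isometric automorphisms $\operatorname{diag}(1,-1,-1)$ and $\operatorname{diag}(-1,1,-1)$, which have no common nonzero fixed vector. So it is balanced for all radii below the injectivity radius. Its minimal distance, however, has order $\varepsilon^2$.

**What remains open.** The bound in Theorem 1 is computable in principle, but the proof gives no usable numerical value. The complete list of universal optima is still unknown for every $n\ge4$.
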